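\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ind}{\mathrm{Ind}}

\begin{document}

\title{Effective non-escape of mass for Hecke eigenfunctions on congruence quotients}
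\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We rule out escape of mass for Hecke eigenfunctions on the congruence quotients of unitary groups of any signature and of groups of type $\mathrm{B}_2$ and $\mathrm{G}_2$. This covers Picard modular varieties of every dimension and Siegel modular threefolds. The result is effective: the points of discreteness radius below $r$ carry mass at most $\beta r^\delta$, uniformly in the eigenfunction. For an arbitrary simple group over a number field we obtain the same bound under a weak form of the Ramanujan property. Both statements follow from a contraction inequality for a Margulis function.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an adjoint, absolutely simple and isotropic group over a number field $F$ with adele ring $\Ade$. Fix a compact open subgroup $K_f$ of $G(\Ade_f)$. The space
\[ X=G(F)\backslash G(\Ade)/K_f \]
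is a finite union of non-compact quotients of the Lie group $G_\infty=G(F\otimes\RR)$ by congruence lattices. Fix a finite set of places $S_0$, containing the Archimedean ones, outside of which $K_f$ is hyperspecial.

By a \emph{Hecke eigenfunction} we mean a bounded function $\phi$ on $X$ with $\|\phi\|_2=1$ which is an eigenfunction of the spherical Hecke algebra at each place $v\notin S_0$. It determines the probability measure $\mu_\phi=|\phi|^2\,\mathrm{dvol}$. The problem of \emph{escape of mass} asks whether every weak-$*$ limit of such measures is still a probability measure. The basic case is the following.

\begin{theorem}[Soundararajan \cite{Sou}]
A normalized Hecke--Maass cusp form for $\SL_2(\ZZ)$ has mass $O(T^{-1/2}\log eT)$ in the region $\{y\ge T\}$ of the modular surface, for all $T\ge1$ and with an absolute implied constant.
\end{theorem}

Together with the work of Lindenstrauss \cite{Lin}, this proved the arithmetic quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} for that surface. The theorem was extended to $\SL_2$ over number fields by Zaman \cite{Zam} and to a congruence quotient of hyperbolic $4$-space by de Faveri and Shem-Tov \cite{dFST}. Non-arithmetic surfaces are considered in \cite{CLT}. The problem for more general groups is discussed by Silberman and Venkatesh \cite{SV2}. We solve it for all unitary groups and for all groups of type $\mathrm B_2$ or $\mathrm G_2$.

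Let $G_x$ be the stabilizer in $G_\infty$ of the point $x\in X$. Let $\mathrm B_r$ be the ball of radius $r$ about the identity for some Riemannian metric on $G_\infty$.

\begin{theorem}\label{thm:main}
Assume that $G$ has type ${}^2\mathrm A_n$, $\mathrm B_2$ or $\mathrm G_2$. There are constants $\beta,\delta>0$ such that every Hecke eigenfunction $\phi$ satisfies
\begin{equation}\label{eq:main}
\mu_\phi(\{x\in X : G_x\cap \mathrm B_r\neq\{1\}\})\le\beta r^\delta\qquad\forall\, 0<r<1.
\end{equation}
\end{theorem}

The exponent $\delta$ depends only on $G$. The constant $\beta$ depends in addition on $K_f$, on $S_0$ and on the metric. No bound on the Hecke eigenvalues is assumed, and $\phi$ need not satisfy any differential equation. The theorem therefore applies to Maass cusp forms, to their microlocal lifts \cite{SV1} and to holomorphic cusp forms of all weights.

Type ${}^2\mathrm A_n$ includes the non-compact congruence quotients of complex hyperbolic spaces, and more generally those of $\mathrm{PU}(p,q)$. Type $\mathrm B_2$ includes the Siegel modular threefolds and their analogues over number fields.

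\subsection*{The case of an arbitrary group}
Call a place $v\notin S_0$ \emph{split} if $G$ splits over $F_v$, and let $q_v$ be its norm. The Satake parameter of $\phi$ at such a place is a homomorphism $\chi_v$ from the cocharacter lattice to $\CC^\times$, defined up to the Weyl group. We say that $\chi_v$ is \emph{$\theta$-tempered} if $|\chi_v(\alpha^\vee)|\le q_v^\theta$ for every coroot $\alpha^\vee$. The Ramanujan property is the case $\theta=0$.

\begin{theorem}\label{thm:general}
For every $G$ there are $\theta,\delta>0$ with the following property. Given $Q_0$ there is $\beta>0$ such that Equation \eqref{eq:main} holds for each Hecke eigenfunction which, for every $Q\ge Q_0$, is $\theta$-tempered at no fewer than $Q^{2/3}$ split places with $Q\le q_v\le2Q$.
\end{theorem}

By the Chebotarev density theorem this covers all forms which are tempered outside $S_0$. Holomorphic Siegel eigenforms of degree $g$ and weight greater than $g$ with cuspidal transfer to $\GL_{2g+1}$ are examples \cite{Clo}. We have not been able to remove the hypothesis of Theorem \ref{thm:general} in general. In particular, non-tempered lifts on large symplectic and orthogonal groups are not treated here.

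\subsection*{The key inequality}
Gelander, Levit and Margulis \cite{GLM} proved the estimate \eqref{eq:main} for stationary measures. They show that a small negative power of the discreteness radius is contracted by an averaging operator up to an additive constant, the reason being that the thin part is governed by a single subgroup of a special kind. They also deduce that the averaging operator has norm less than one on the thin part \cite[Theorem 9.3]{GLM}.

We prove an inequality of a similar shape for the measures $\mu_\phi$. Our Margulis function is a small power of $e^h$, where $h$ is the height function of \S\ref{sec:height}. Functions of this kind go back to \cite{EMM,EM}. From now on $\mu_\phi$ is regarded as a measure on $G(F)\backslash G(\Ade)$. For $\delta_0>0$ put
\begin{equation}\label{eq:Psi}
\Psi(t)=\delta_0(t-\sqrt t),\qquad \cN(\phi)=\sup_{t\ge1}e^{\Psi(t)}\mu_\phi(\{h\ge t\}).
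\end{equation}

\begin{theorem}[The key inequality]\label{thm:key}
There are constants $\delta_0,b>0$ such that every Hecke eigenfunction as in Theorem \ref{thm:main} or Theorem \ref{thm:general} satisfies $\cN(\phi)<\infty$ and
\[ \cN(\phi)\le\tfrac12\,\cN(\phi)+b. \]
The constant $\delta_0$ depends only on $G$, and $b$ depends only on $G,K_f,S_0$ and $Q_0$.
\end{theorem}

The measure $\mu_\phi$ is not stationary, and the eigenvalues of $\phi$ may lie in the continuous spectrum of the cusp. A gap for one operator is thus of no use. Its replacement is Theorem \ref{thm:quasi}: the Hecke operators at \emph{many} places have no joint approximate eigenfunction in a slab of the cusp, even after conjugation by a small power of the height.

The use of many primes together with an extremal height is due to Soundararajan \cite{Sou}. Localization by a strictly convex weight is the method of Carleman estimates, see e.g.\ \cite{FH}. Expressing Hecke operators through a parabolic subgroup is classical \cite{And}. The argument of \S\ref{sec:ranktwo} is in the spirit of Howe's work on matrix coefficients \cite{Howe}.

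\subsection*{Quantum limits are probability measures}
The sublevel sets of $h$ are relatively compact. So the key inequality gives the following.

\begin{cor}\label{cor:tight}
In the situation of Theorem \ref{thm:main}, or of Theorem \ref{thm:general} with $Q_0$ fixed, every weak-$*$ limit of the measures $\mu_\phi$ is a probability measure.
\end{cor}

Throughout, $C$ denotes a large constant and $c$ a small positive one. They may change from line to line. They depend only on $G$ unless stated otherwise.

\section{Averages of commuting shifts}\label{sec:shifts}

Let $\cY$ be a separable Hilbert space and $\cC$ a commutative $C^*$-algebra of operators on $\cY$. The algebra $\cC$ acts on $L^2(\RR;\cY)$ and commutes with the shifts $\tau_uf(t)=f(t+u)$. A function has \emph{width} at most $D$ if it vanishes outside an interval of length $D$.

We show that different shifts of a function of bounded width cannot almost cancel. Fix an integer $d\ge1$, a number $D\ge1$ and a function $f\in L^2(\RR;\cY)$ of width at most $D$. The indices $i$ and $j$ range over $\{-d,\dots,d\}$.

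\begin{lemma}\label{lem:one step}
If $u\ge1$ and $c_i\in\cC$ then
\[ \|c_jf\|\le(8dD)^{2d}\,\Big\|\sum_ic_i\tau_{iu}f\Big\|\qquad\forall j. \]
\end{lemma}

\begin{proof}
By the spectral theorem we may assume that $\cY=\CC$. Put $\tau=\tau_u$ and $N=\lfloor D\rfloor+2d+1\le4dD$. If $g$ has width at most $D+2du$ then $g$ and $\tau^{\pm N}g$ have disjoint supports. For $|\lambda|\le1$ it follows that
\[ \|g\|\le\|(1-\lambda^N\tau^{\pm N})g\|\le N\|(1-\lambda\tau^{\pm1})g\|. \]
Up to a power of $\tau$, the operator $\sum c_i\tau^i$ is a scalar $a$ times a product of at most $2d$ factors $1-\lambda\tau^{\pm1}$ with $|\lambda|\le1$. In particular $|c_j|\le2^{2d}|a|$. Apply the displayed inequality to one factor at a time.
\end{proof}

The shifts coming from different places will have slightly different steps. The next statement allows for this.

\begin{prop}\label{prop:many steps}
Let $S$ be a finite set. For $v\in S$ let $c_{v,j}\in\cC$ and $u_v\ge1$, and assume that $|u_v-u_w|\le\vartheta$ for all $v,w\in S$. Write $\operatorname{avg}$ for the average over $v\in S$. Then
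\[ \|\operatorname{avg}c_{v,0}f\|\le(16dD)^{2d}\Big(\Big\|\operatorname{avg}\sum_jc_{v,j}\tau_{ju_v}f\Big\|+\sqrt{2d\vartheta}\,\operatorname{avg}\sum_j\|c_{v,j}f\|\Big). \]
\end{prop}

\begin{proof}
Consider the windowed Fourier transform
\[ Jg(\nu,t)=(2\pi)^{-1/2}\int_t^{t+1}g(s)e^{-\mathrm i\nu s}\,\mathrm ds. \]
It commutes with $\cC$ and satisfies $J\tau_a=e^{\mathrm i\nu a}\tau_aJ$, where shifts act on the variable $t$. By the Plancherel theorem $J$ is an isometry into $L^2(\RR^2;\cY)$ and
\[ \|(\tau_a-\tau_{a'})Jg\|\le\sqrt{2|a-a'|}\,\|g\|. \]
Let $u$ be one of the $u_v$. Then $J(\operatorname{avg}\sum_jc_{v,j}\tau_{ju_v}f)$ differs from
\[ \sum_j\big(\operatorname{avg}e^{\mathrm i\nu ju_v}c_{v,j}\big)\tau_{ju}Jf \]
by at most $\sqrt{2d\vartheta}\operatorname{avg}\sum_j\|c_{v,j}f\|$ in norm. For each $\nu$ the function $Jf(\nu,\cdot)$ has width at most $2D$. Apply Lemma \ref{lem:one step} to it with $j=0$, square, and integrate over $\nu$.
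\end{proof}

\section{The height function}\label{sec:height}

We use reduction theory as presented in \cite[I.1--I.2]{MW}. Fix a minimal $F$-parabolic subgroup $P_0$ and a maximal $F$-split torus in it, with real cocharacter space $\mathfrak a$. Fix a maximal compact subgroup $K=\prod K_v$ in good position, so that $G(\Ade)=P_0(\Ade)K$. Let $H:G(\Ade)\to\mathfrak a$ be the Harish-Chandra map and $\exp:\mathfrak a\to G_\infty$ its usual section.

The letter $P=MU$ will always denote a standard maximal $F$-parabolic subgroup. Let $\alpha_P$ be the corresponding simple root and $\delta_P=e^{\langle2\rho_P,H(\cdot)\rangle}$ the modulus character. Let $H^*\in\mathfrak a$ be the vector on which all simple roots equal $1$. Put $c_P=\langle2\rho_P,H^*\rangle^{-1}\le1$ and $\omega_P=2c_P\rho_P$. Define
\[ t_P(g)=\langle\omega_P,H(g)\rangle,\qquad h(g)=\max_P\sup_{\gamma\in G(F)}t_P(\gamma g). \]
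Both functions are right $K$-invariant. The first is defined on $P(F)\backslash G(\Ade)$ and the second on $G(F)\backslash G(\Ade)$.

Let $P(\Ade)^1$ be the kernel of $\delta_P$. Let $H_P\in\mathfrak a$ be central in $M$ with $\langle\omega_P,H_P\rangle=1$. The space
\[ Y=\big(P(F)\backslash P(\Ade)^1\big)\times K \]
has finite invariant volume. After normalizing this volume we have
\begin{equation}\label{eq:Iwasawa}
\int_{P(F)\backslash G(\Ade)}\varphi=\int_\RR\int_Y\varphi(p\exp(tH_P)\kappa)\,e^{-t/c_P}\,\mathrm dp\,\mathrm d\kappa\,\mathrm dt.
\end{equation}

\begin{prop}\label{prop:height}
The function $h$ is finite and has the following properties.
\begin{enumerate}
\item Its sublevel sets are relatively compact, and $\mathrm{vol}(\{h\ge t\})\le Ce^{-t}$ for $t\ge0$.
\item There is $0<\varepsilon<\frac12$ such that for all large $t_0$ and all $P$ the set
\[ \{g\in P(F)\backslash G(\Ade) : t_P(g)\ge(1-\varepsilon)t_0,\ h(g)\le(1+\varepsilon)t_0\} \]
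maps injectively to $G(F)\backslash G(\Ade)$.
\item If $g$ represents $x\in X$ and $G_x\cap\mathrm B_r\ne\{1\}$ with $r<1$, then $h(g)\ge c\log\frac1r-C$. Here $C$ may depend on $K_f$ and on the metric.
\end{enumerate}
\end{prop}

\begin{proof}
There is a Siegel set $\mathfrak S$ with $G(\Ade)=G(F)\mathfrak S$. Each $s\in\mathfrak S$ satisfies $\alpha(H(s))\ge-C$ for all simple roots $\alpha$, and $\exp(-H(s))s$ lies in a fixed compact set. We claim that
\begin{equation}\label{eq:gap}
t_P(\gamma s)\le t_P(s)-c_P\,\alpha_P(H(s))+C\qquad\forall s\in\mathfrak S,\ \gamma\in G(F)\setminus P(F).
\end{equation}
Let $e$ span the top exterior power of $\mathrm{Lie}(U)$ and let $V$ be the $G$-module that it generates. The line $Fe$ has stabilizer $P$ and weight $2\rho_P$. It generates $V$ under the opposite unipotent radical. So it has a complement whose weights have the form $2\rho_P-\alpha_P-\sum n_\alpha\alpha$ with $n_\alpha\ge0$. The rational vector $\gamma^{-1}e$ has a non-zero component of such a weight $\lambda$. For an adelic height $\|\cdot\|$ on $V$ the product formula gives
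\[ e^{-\langle2\rho_P,H(\gamma s)\rangle}\asymp\|s^{-1}\gamma^{-1}e\|\asymp\|\exp(-H(s))\gamma^{-1}e\|\ge c\,e^{-\langle\lambda,H(s)\rangle}. \]
This proves the claim.

It follows that $h(s)=\max_Pt_P(s)+O(1)$, and hence that $\|H(s)\|\le C\max\{h(s),1\}$. This gives finiteness and the first half of (1). The second half follows from Equation \eqref{eq:Iwasawa}.

To prove (2), suppose that $\gamma s$ lies in the given set, with $s\in\mathfrak S$ and $\gamma\in G(F)$. We must show that $\gamma\in P(F)$. By Equation \eqref{eq:gap} we have $t_P(s)\ge(1-\varepsilon)t_0-C$. The $\omega_{P'}$ are positive multiples of the fundamental weights, so that
\[ \alpha_P=a\,\omega_P-\sum_{P'\ne P}a_{P'}\omega_{P'}\qquad\text{with}\quad a_{P'}\ge0,\quad a-\sum a_{P'}=1. \]
Therefore $\alpha_P(H(s))\ge(1-2a\varepsilon)t_0-C$. If $\gamma\notin P(F)$ then Equation \eqref{eq:gap} gives
\[ (1-\varepsilon)t_0\le(1+\varepsilon)t_0-c_P(1-2a\varepsilon)t_0+C. \]
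This is false for small $\varepsilon$ and large $t_0$.

In (3) we may take $g=s\in\mathfrak S$. There is $1\ne\gamma\in G(F)$ with $s^{-1}\gamma s\in\mathrm B_r\times K_f$. The matrix $\mathrm{Ad}(\gamma)-1$ is non-zero and has bounded denominators, so its Archimedean norm is bounded below. This norm is also $O(re^{C\|H(s)\|})$. The assertion follows.
\end{proof}

\section{Hecke operators in a cusp}\label{sec:cusp}

Fix $P=MU$. Enlarge $S_0$ so that at every split place $K_v=G(\cO_v)$ is a factor of $K_f$, and $P$ and $M$ are a standard parabolic and Levi subgroup of a Chevalley group over the valuation ring $\cO_v$. Let $\varpi$ denote a uniformizer.

Put $\cY=L^2(Y)$ and $\cH=L^2(\RR;\cY)$. By Equation \eqref{eq:Iwasawa} the map
\begin{equation}\label{eq:tilde}
\varphi\mapsto\tilde\varphi,\qquad\tilde\varphi(t)(p,\kappa)=e^{-t/2c_P}\varphi(p\exp(tH_P)\kappa)
\end{equation}
embeds $L^2(P(F)\backslash G(\Ade))$ isometrically in $\cH$.

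For a split place $v$ and $g\in P(F_v)$ let $\varrho(g)$ be the unitary operator on $\cY$ which translates $p$ on the right by $g\exp(-t_P(g)H_P)$. Then
\[ \pi(g)=\varrho(g)\tau_{t_P(g)} \]
is a unitary representation of $P(F_v)$ on $\cH$. The representations at different places commute. We have $t_P(g)=ju_v$, where $u_v=c_P\log q_v$ and $j\in\ZZ$. The integer $j$ is the \emph{degree} of $\pi(g)$. Any linear combination $R$ of the operators $\pi(g)$ is a sum of homogeneous components $R_j$. We write
\[ R^\sigma=e^{\sigma t}Re^{-\sigma t}=\sum_je^{-\sigma ju_v}R_j. \]

The spherical Hecke algebra of $G(F_v)$ acts on the $P(\cO_v)$-fixed vectors of $\cH$. Namely, a double coset $\coprod g_iK_v$ with $g_i\in P(F_v)$ acts as
\begin{equation}\label{eq:Hecke}
\sum_i\delta_P(g_i)^{1/2}\pi(g_i).
\end{equation}
This is its action on the $K_v$-fixed vectors of the unitarily induced representation $\Ind_{P(F_v)}^{G(F_v)}\pi$. Under Equation \eqref{eq:tilde} it corresponds to the usual action on $K_v$-invariant functions. Let $T_v(s)$ denote the Hecke operator whose Satake transform is the Weyl-invariant Laurent polynomial $s$.

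The following theorem is proved in this section and the next two.

\begin{theorem}\label{thm:quasi}
There are a finite set $\cF$ of Weyl-invariant Laurent polynomials and constants $\sigma_0,\theta,C_0>0$, depending only on $G$, with the following property.

Let $D\ge1$, $Q\ge(2D)^{C_0}$ and $0\le\sigma\le\sigma_0$. Let $S$ be a set of at least $Q^{2/3}$ split places with $Q\le q_v\le2Q$, and let $\chi_v$ be a Satake parameter for each $v\in S$. Assume that $G$ is as in Theorem \ref{thm:main} or that every $\chi_v$ is $\theta$-tempered. Then no unit vector $f\in\cH$ of width at most $D$, fixed by $P(\cO_v)$ for all $v\in S$, satisfies
\begin{equation}\label{eq:quasi}
\|T_v(s)^\sigma f-s(\chi_v)f\|\le Q^{-1}\qquad\forall v\in S,\ s\in\cF.
\end{equation}
\end{theorem}

Until the end of \S\ref{sec:unitary} we assume, towards a contradiction, that $f$ is such a vector. A quantity is called \emph{tame} if it is at most $(2D)^CQ^{C(\sigma_0+\theta)}$. Finitely many tame bounds will occur. We choose $\sigma_0$ and $\theta$ so small and $C_0$ so large that each of them is at most $Q^{1/7}$. This also allows us to assume that $Q$ is large and that $u_v\ge1$.

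\subsection*{Relations in the Levi subgroup}
Let $\cY_0\subset\cY$ be the subspace fixed by $M(\cO_v)$ for all $v\in S$. The function $f$ takes values in $\cY_0$. The spherical Hecke algebras of the groups $M(F_v)$ act on $\cY_0$ through $\varrho$ and generate a commutative $C^*$-algebra $\cC$. Through $\pi$, an element of degree $j$ acts on $L^2(\RR;\cY_0)$ as an element of $\cC$ times $\tau_{ju_v}$. This is the setting of \S\ref{sec:shifts}.

Let $E_v$ be the orthogonal projection onto the $U(\cO_v)$-fixed vectors.

\begin{definition}\label{def:relation}
A \emph{relation} at $v$ is an element $R=\sum_{|j|\le C}R_j$ of the spherical Hecke algebra of $M(F_v)$, acting through $\pi$, such that
\begin{enumerate}
\item $Q\|E_vRf\|$ is tame,
\item $\|R_jf\|$ is tame for every $j$, and
\item $\operatorname{Re}\langle R_0f,f\rangle\ge\frac12$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:no relations}
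It is impossible that there is a relation at every $v\in S$.
\end{prop}

\begin{proof}
Let $R_v$ be a relation at $v$. By the pigeonhole principle some subset $S'\subset S$ with $|S'|\ge\frac12Q^{1/3}$ satisfies $|u_v-u_w|\le Q^{-1/3}$ for all $v,w\in S'$. We average over $S'$.

The vector $(1-E_v)R_vf$ is annihilated by $E_v$ and fixed by $E_w$ for all $w\ne v$. These vectors are therefore pairwise orthogonal. By (1) and (2) the norm of $\operatorname{avg}R_vf$ is at most a tame multiple of $Q^{-1/6}$. By Proposition \ref{prop:many steps} with $\vartheta=Q^{-1/3}$, the same holds for $\operatorname{avg}(R_v)_0f$. This contradicts (3).
\end{proof}

It remains to construct a relation at a given $v\in S$. We drop the index $v$ from $E_v$, $q_v$, $\cO_v$, $T_v$ and $\chi_v$.

\subsection*{The tempered case}
Let $\zeta$ be the sum of the coroots of the absolute roots in $U$. It is a dominant cocharacter, central in $M$. Put $z=\zeta(\varpi)$. The operator $\pi(z)$ has non-zero degree. Let $W$ be the absolute Weyl group and define $s_j$ by
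\[ \prod_{\lambda\in W\zeta}(1-e^{-\lambda}x)=\sum_{j\ge0}s_jx^j. \]
We include all the $s_j$ in $\cF$. Note that $s_0=1$.

\begin{lemma}\label{lem:polynomial}
The element $R=\sum_js_j(\chi)\pi(z^j)^\sigma$ has $R_0=1$ and satisfies condition (1) of Definition \ref{def:relation}. It is a relation if all the $|s_j(\chi)|$ are tame.
\end{lemma}

\begin{proof}
Let $I$ be the standard Iwahori subgroup. We use Bernstein's description of its Hecke algebra \cite{HKP}. There is an algebra homomorphism $e^\lambda\mapsto\Theta_\lambda$ with $\Theta_{j\zeta}=\delta_P(z^j)^{1/2}1_{Iz^jI}$ for $j\ge0$. The image of an invariant polynomial $s$ is central and acts on $K_v$-fixed vectors as $T(s)$.

Since $\sum_je^{j\zeta}s_j=0$, the operator $\sum_j\Theta_{j\zeta}T(s_j)$ kills the $K_v$-fixed vectors of $\Ind\pi$. The double coset $Iz^jI$ is the disjoint union of the $\delta_P(z^j)^{-1}$ cosets $uz^jI$ with $u\in U(\cO)/z^jU(\cO)z^{-j}$. Evaluating at the identity gives
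\[ \sum_jE\pi(z^j)T(s_j)=0 \]
on the $P(\cO)$-fixed vectors of $\cH$. Consequently
\[ ERf=\sum_jE\pi(z^j)^\sigma\big(s_j(\chi)-T(s_j)^\sigma\big)f. \]
Condition (1) follows from Equation \eqref{eq:quasi}. The other assertions are clear.
\end{proof}

If $\chi$ is $\theta$-tempered then the $|s_j(\chi)|$ are tame. This proves Theorem \ref{thm:quasi} in the tempered case.

\section{Groups of rank two}\label{sec:ranktwo}

Assume that $G$ has type $\mathrm B_2$ or $\mathrm G_2$. In this section algebraic groups stand for their $F_v$-points. The subgroup $P$ remains maximal over $F_v$, and $M$ has semisimple rank one.

\begin{prop}\label{prop:ranktwo}
The numbers $|s_j(\chi)|$ are tame. In particular there is a relation at $v$.
\end{prop}

Recall that a unitary representation is \emph{tempered} if it is weakly contained in the regular one. This property passes to subrepresentations, direct integrals and induced representations. It holds for all unitary representations of amenable groups.

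\begin{lemma}\label{lem:tempered}
If a separable unitary representation $\pi'$ of $P$ has no non-zero $U$-fixed vector then $\Ind_P^G\pi'$ is tempered.
\end{lemma}

\begin{proof}
By disintegration we may assume that $\pi'$ is irreducible. Let $U=U_1\supset U_2\supset\cdots$ be the lower central series. Its quotients are irreducible modules for the derived group of $M$. Their dimensions are $(3)$ or $(2,1)$ in type $\mathrm B_2$, and $(4,1)$ or $(2,1,2)$ in type $\mathrm G_2$.

Let $U_i$ be the last term which acts non-trivially. By Mackey's theory $\pi'$ is induced from $M_\xi U$, where $M_\xi$ is the stabilizer of a non-trivial character $\xi$ of $U_i/U_{i+1}$, and $U_i$ acts by $\xi$ in the inducing representation. If $\dim U_i/U_{i+1}>1$ then $M_\xi$ does not contain the derived group of $M$. In that case $M_\xi U$ is virtually solvable and we are done.

Otherwise $i=2$, the group $U/U_3$ is a Heisenberg group, and $J=\SL_2\ltimes U$ has finite index in $M_\xi U$. It suffices to show that $\Ind_J^G\pi_0$ is tempered for every irreducible $\pi_0$ in which $U_2$ acts by $\xi$. By the Stone--von Neumann theorem $\pi_0=\mathsf w\otimes\mathsf t$, where $\mathsf w$ is the Weil representation and $\mathsf t$ is an irreducible unitary representation of a double cover of $\SL_2$.

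Let $g\in\SL_2$ have Cartan component $\mathrm{diag}(a,a^{-1})$ with $|a|\ge1$, and let $u\in U$. In the Schr\"odinger model, a coefficient of $\mathsf w(ug)$ between Schwartz functions is bounded using their $L^1$ and $L^\infty$ norms. Uniformly in $u$ it is $O(|a|^{-2})$ if $\dim U/U_2=4$ and $O(|a|^{-1/2})$ if $\dim U/U_2=2$.

In the second case $\mathsf t$ is a genuine representation of the metaplectic group. Such a representation is tempered, a complementary series of exponent less than $\frac12$, or an even Weil representation \cite{Gel,BS}. Its smooth coefficients are therefore $O(|a|^{-1/2})$. In both cases $\pi_0$ has a total set of vectors $x$ with
\[ |\langle\pi_0(ug)x,x\rangle|=O_x(|a|^{-1})=O_x(\Xi(g)), \]
where $\Xi$ is the Harish-Chandra function of $\SL_2$. As a function on $J$, it is a diagonal coefficient of a representation $\pi_1$ induced from a solvable subgroup.

The representation $\Ind_J^G\pi_0$ has a total set of vectors with diagonal coefficients
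\[ g\mapsto\int_G\int_J\eta(g^{-1}yj)\overline{\eta(y)}\,\langle\pi_0(j)x,x\rangle\,\mathrm dj\,\mathrm dy,\qquad\eta\in C_c^\infty(G). \]
Replace $\eta$ by $|\eta|$ and the inner coefficient by a multiple of $\Xi$. This dominates each such function by a smooth coefficient of the tempered representation $\Ind_J^G\pi_1$. By \cite{CHH}, smooth coefficients of tempered representations lie in $L^{2+\epsilon}(G)$ for all $\epsilon>0$, and a vector with such a diagonal coefficient generates a tempered representation. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ranktwo}]
Write $\cH=\cH'\oplus\cH''$, where $\cH'$ consists of the $U$-fixed vectors, and write $f=f'+f''$ accordingly. This decomposition is preserved by $\pi(P)$ and by multiplication by functions of $t$.

On $\cH'$ we have $E=1$. So the element $R$ of Lemma \ref{lem:polynomial} satisfies $\|Rf'\|\le\|ERf\|$. Since $R_0=1$, Lemma \ref{lem:one step} shows that $Q\|f'\|$ is tame. Hence $\|f''\|\ge\frac12$.

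By Lemma \ref{lem:tempered} the norm of $T(s_j)$ on the $P(\cO)$-fixed vectors of $\cH''$ is at most the maximum of $|s_j|$ over the unitary parameters. The homogeneous components of $T(s_j)$ obey the same bound, being the Fourier coefficients of $\nu\mapsto e^{\mathrm i\nu t}T(s_j)e^{-\mathrm i\nu t}$. So $T(s_j)^\sigma$ has tame norm on that space. Projecting Equation \eqref{eq:quasi} to $\cH''$ shows that $|s_j(\chi)|$ is tame.
\end{proof}

\section{Unitary groups}\label{sec:unitary}

Assume that $G$ has type ${}^2\mathrm A_{n-1}$, so that $G(F_v)=\mathrm{PGL}_n(F_v)$. We pull everything back to $\GL_n(F_v)$. The subgroup $P$ corresponds to an orbit of the diagram involution. It is therefore block upper triangular with blocks of sizes $(k,m,k)$, where $k\ge1$ and $m=n-2k\ge0$. The modulus character does not involve the middle block. Large Hecke eigenvalues can be carried by that block, and we will have to divide them out.

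\begin{prop}\label{prop:unitary}
There is a relation at $v$.
\end{prop}

For $0\le r\le n$ let $T_r$ be $q^{-r(n-r)/2}$ times the double coset of $\mathrm{diag}(\varpi1_r,1_{n-r})$. Its Satake transform is the $r$-th elementary symmetric polynomial, which we include in $\cF$. Let $\lambda_r$ be its value at $\chi$. Let $a_i$, $b_j$ and $c_l$ be the analogous normalized operators of the three blocks of $M$, acting through $\pi$. They are zero for indices out of range. Their degrees are $-(n-k)i$, $0$ and $(n-k)l$ respectively. We have
\begin{equation}\label{eq:Tr}
T_r=E\sum_{i+j+l=r}a_ib_jc_l.
\end{equation}
Indeed, the cosets in $T_r$ correspond to the subspaces of codimension $r$ in $\FF_q^n$. Write $(n_1,n_2,n_3)=(k,m,k)$. The subspaces with given graded pieces of codimensions $r_1,r_2,r_3$ form a single $U(\cO)$-orbit of size $\prod_{\mu<\nu}q^{r_\mu(n_\nu-r_\nu)}$. On this orbit $\delta_P^{1/2}$ equals $\prod_{\mu<\nu}q^{(r_\nu n_\mu-r_\mu n_\nu)/2}$. The product of these two numbers is $q^{(r(n-r)-\sum r_\mu(n_\mu-r_\mu))/2}$. So Equation \eqref{eq:Tr} follows from Equation \eqref{eq:Hecke}.

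\subsection*{Removing the projection}
We first show that the projection $E$ in Equation \eqref{eq:Tr} only affects terms of lower order.

\begin{lemma}\label{lem:Hankel}
Let $V$ be a space of matrices over $F_v$ with $k$ rows and any fixed number of columns. Consider a unitary representation of $\GL_k(F_v)\ltimes V$ and a vector $\psi$ fixed by $\GL_k(\cO)\ltimes V(\cO)$. Let $E_V$ be the projection onto the $V(\cO)$-fixed vectors. Then
\[ \|(1-E_V)a_j\psi\|^2\le C\sum_{s<j}\|a_s\psi\|^2, \]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $L_0=\cO^k$. For a lattice $L=gL_0$ put $\psi_L=g\psi$. Write $L\subset_sL'$ if $L\subset L'$ and $L'/L\cong\FF_q^s$. Then
\[ a_s\psi=q^{-s(k-s)/2}\sum_{L\subset_sL_0}\psi_L,\qquad a_s^*\psi=q^{-s(k-s)/2}\sum_{L_0\subset_sL}\psi_L. \]
These two vectors have the same norm because the spherical algebra is commutative.

Bounded Borel functions of a character $\xi\in\widehat V$ act by the spectral theorem. Let $N_\xi$ be the $\cO$-module of all $x\in F_v^k$ such that $\xi$ is trivial on the matrices with columns in $\cO x$. The vector $\psi_L$ is supported on $\{\xi:L\subset N_\xi\}$. The projection $E_V$ is the indicator function of this set for $L=L_0$. Put $d_L(\xi)=\dim\,(N_\xi\cap\varpi^{-1}L)/L$ if $L\subset N_\xi$, and $d_L(\xi)=0$ otherwise.

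Say that $(L,L')$ has \emph{type $r$} if $L\cap L'\subset_rL$ and $L\cap L'\subset_rL'$. For a real function $\gamma$ on $\{0,\dots,k\}$ define
\[ \mathcal K_r(\gamma)=q^{-r(k-r)}\sum_{L':\ (L,L')\text{ of type }r}\langle\gamma(d_{L\cap L'})\psi_L,\psi_{L'}\rangle. \]
This does not depend on $L$. Only characters with $L+L'\subset N_\xi$ contribute to a term. For such $\xi$, the space $\mathsf W=\varpi^{-1}(L\cap L')/(L+L')$ of dimension $k-2r$ contains the subspace $\mathsf W_\xi$ cut out by $N_\xi$, of dimension $d_{L\cap L'}(\xi)-2r$. For $s\ge r$, the number of subspaces of $\mathsf W$ of dimension $s-r$, or of codimension $s-r$, is at most
\begin{equation}\label{eq:count}
4q^{(s-r)(k-r-s)}=4q^{s(k-s)-r(k-r)}.
\end{equation}

We claim that
\begin{equation}\label{eq:Ks}
|\mathcal K_s(\gamma)|\le C\|\gamma\|_\infty\sum_{r\le s}\|a_r\psi\|^2.
\end{equation}
Expand $\langle\gamma(d_{L_0})a_s^*\psi,a_s^*\psi\rangle$ as a sum over the triples $L^-\subset_sL$, $L^-\subset_sL'$ with $L^-$ fixed. The summand is $\GL_k(F_v)$-invariant, and this group is transitive on pairs $L^-\subset_sL$. Each lattice is the smaller member of as many such pairs as it is the larger. So we may fix $L$ instead of $L^-$.

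The pair $(L,L')$ has some type $r\le s$. Given this pair, the possible $L^-$ correspond to the subspaces $\mathsf W'=\varpi^{-1}L^-/(L+L')$ of codimension $s-r$ in $\mathsf W$. Moreover $d_{L^-}=s+r+\dim(\mathsf W'\cap\mathsf W_\xi)$. Thus $\sum_{L^-}\gamma(d_{L^-})$ is a function of $d_{L\cap L'}$ alone. By Equation \eqref{eq:count},
\[ \langle\gamma(d_{L_0})a_s^*\psi,a_s^*\psi\rangle=\mathcal K_s(\gamma)+\sum_{r<s}\mathcal K_r(\gamma_r)\qquad\text{with}\quad\|\gamma_r\|_\infty\le4\|\gamma\|_\infty. \]
The claim follows by induction on $s$.

Now expand $\|(1-E_V)a_j\psi\|^2$ as a sum over the triples $L\subset_jL^+$, $L'\subset_jL^+$, and again fix $L$. For a pair of type $r\le j$ the possible $L^+$ correspond to the subspaces of $\mathsf W$ of dimension $j-r$. The factor $1-E_V$ retains those which are not contained in $\mathsf W_\xi$. Their number is a function of $d_{L\cap L'}$, and it is zero if $r=j$. Hence
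\[ \|(1-E_V)a_j\psi\|^2=\sum_{r<j}\mathcal K_r(\gamma'_r)\qquad\text{with}\quad\|\gamma_r'\|_\infty\le4. \]
We conclude by Equation \eqref{eq:Ks}.
\end{proof}

Write $U=V'\rtimes V''$, where $V'$ consists of the blocks $(1,2)$ and $(1,3)$, and $V''$ is the block $(2,3)$. Both groups are abelian, and $1-E=(1-E_{V'})+E_{V'}(1-E_{V''})$. If $g\in M$ is an integral matrix in the third block then $g^{-1}U(\cO)g\subset U(\cO)$. If it is an integral matrix in the second block then $g^{-1}V'(\cO)g\subset V'(\cO)$. The first block commutes with $V''$. So $b_jc_lf$ is fixed by $V'(\cO)$ and $a_ic_lf$ is fixed by $V''(\cO)$. Lemma \ref{lem:Hankel} applied to $\GL_k\ltimes V'$ and to $\GL_m\ltimes V''$ gives
\begin{equation}\label{eq:lower order}
\|(1-E)a_ib_jc_lf\|\le C\max_{i'+j'+l'<i+j+l}\|a_{i'}b_{j'}c_{l'}f\|.
\end{equation}

\subsection*{Locating the large eigenvalues}
For a polynomial $p=\sum p_rx^r$ and $Z\ge1$ put $|p|_Z=\max_r|p_r|Z^{-r}$. Rescaling and compactness show that $|pp'|_Z$ and $|p|_Z|p'|_Z$ agree up to a factor depending only on the degrees.

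\begin{proof}[Proof of Proposition \ref{prop:unitary}]
Realize $\cC$ by multiplication operators on some space $L^2(\Sigma)$. The unit vector $f\in L^2(\RR\times\Sigma)$ induces a probability measure on $\Sigma$. After discarding their shifts, the operators $a_i,b_j,c_l$ become bounded random variables, denoted by the same letters. For a homogeneous polynomial expression $R$ in these operators, $\|Rf\|$ is the $L^2$-norm $\|R\|_2$ of the corresponding random variable. Consider the polynomials
\[ \sA=\sum a_ix^i,\qquad\sB=\sum b_jx^j,\qquad\sC=\sum c_lx^l,\qquad\Lambda=\sum\lambda_rx^r. \]
All four have constant term $1$. For $Z\ge1$ put
\[ \mathcal M_Z=\big\|\,|\sA|_Z|\sB|_Z|\sC|_Z\big\|_2\ge1,\qquad\Delta_Z=\max_{|w|=1}|\sA(wx)\sB(x)\sC(x/w)-\Lambda(x)|_Z. \]

The number $y=e^{\sigma(n-k)u_v}\ge1$ is tame. For $1\le r\le n$ consider the operator
\[ R^{(r)}=\sum_{i+j+l=r}y^{i-l}a_ib_jc_l-\lambda_r. \]
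Equations \eqref{eq:quasi} and \eqref{eq:Tr} give $\|ER^{(r)}f\|\le Q^{-1}$. Together with Equation \eqref{eq:lower order} this yields $\|R^{(r)}f\|\le Cy^kZ^{r-1}\mathcal M_Z$. Up to powers of $y$, the homogeneous components of $R^{(r)}$ are the coefficients of the monomials $x^rw^\nu$ in $\sA(wx)\sB(x)\sC(x/w)-\Lambda(x)$. So Lemma \ref{lem:one step} provides a tame number $L\ge1$ with
\[ \|\Delta_Z\|_2\le LZ^{-1}\mathcal M_Z\qquad\forall Z\ge1. \]
On the other hand, taking $w=1$ gives the pointwise bound
\begin{equation}\label{eq:product}
|\sA|_Z|\sB|_Z|\sC|_Z\le C(|\Lambda|_Z+\Delta_Z).
\end{equation}
Let $Z_0=C_1L$, where $C_1$ is a large constant to be chosen. The last two inequalities imply
\begin{equation}\label{eq:MZ}
\mathcal M_Z\le C|\Lambda|_Z\quad\text{and}\quad\|\Delta_Z\|_2\le CLZ^{-1}|\Lambda|_Z\qquad\forall Z\ge Z_0,
\end{equation}
with $C$ independent of $C_1$.

Let $0<\eta<\frac12$ be a small constant. Let $\mathcal G$ be the event that
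\[ \Delta_Z<\frac{\eta^n}{n+1}|\Lambda|_Z\qquad\forall Z\in\{Z_0,2Z_0,4Z_0,\dots\}. \]
By Equation \eqref{eq:MZ} and Chebyshev's inequality, the complement of $\mathcal G$ has probability at most $C\eta^{-2n}C_1^{-2}$.

We claim that on $\mathcal G$ every zero $x_0$ of $\sA$ or $\sC$ satisfies $|x_0|>(\eta Z_0)^{-1}$. If not, there is $Z\in\{Z_0,2Z_0,\dots\}$ with $1\le Z|x_0|\le\eta^{-1}$. Every point of the circle $|x|=|x_0|$ is a zero of $\sA(wx)\sB(x)\sC(x/w)$ for some $|w|=1$. So $|\Lambda(x)|\le(n+1)\eta^{-n}\Delta_Z<|\Lambda|_Z$ on that circle. This contradicts Cauchy's estimate, and the claim follows.

On $\mathcal G$ we thus have $|\sA\sC-1|_{Z_0}\le C\eta$. Also $|\sB|_{Z_0}\le C|\Lambda|_{Z_0}$ by Equation \eqref{eq:product}. Therefore $|\sB-\Lambda|_{Z_0}\le C\eta|\Lambda|_{Z_0}$ on $\mathcal G$. Fix $\eta$ so that $C\eta\le\frac14$ here. Choose $r$ with
\[ |\lambda_r|Z_0^{-r}=|\Lambda|_{Z_0}\ge1. \]
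Then $|b_r/\lambda_r-1|\le\frac14$ on $\mathcal G$, while $\|b_r/\lambda_r\|_2\le C$ by Equation \eqref{eq:MZ}. Since $b_r$ has degree zero, $\langle b_rf,f\rangle$ is the expectation of $b_r$. If $C_1$ is large enough then the Cauchy--Schwarz inequality on the complement of $\mathcal G$ gives
\begin{equation}\label{eq:half}
\operatorname{Re}\langle\lambda_r^{-1}b_rf,f\rangle\ge\tfrac12.
\end{equation}
In particular $r\le m$.

The operator $c_k$ is unitary. We check that
\[ R=y^k\lambda_r^{-1}c_k^{-1}R^{(r+k)} \]
is a relation. As $c_k$ preserves the range of $E$, we have $Ec_k^{-1}=Ec_k^{-1}E$. Hence $\|ERf\|\le y^kQ^{-1}$, which is (1). By Equation \eqref{eq:MZ} and the choice of $r$, every component satisfies $\|R_jf\|\le Cy^{2k}Z_0^k$, which is (2). The only term of $R^{(r+k)}$ of the same degree as $c_k$ is $y^{-k}b_rc_k$. So $R_0=\lambda_r^{-1}b_r$, and (3) is Equation \eqref{eq:half}.
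\end{proof}

Propositions \ref{prop:no relations}, \ref{prop:ranktwo} and \ref{prop:unitary} complete the proof of Theorem \ref{thm:quasi}.

\section{The key inequality and its consequences}

Take $\cF,\sigma_0,\theta$ and $C_0$ as in Theorem \ref{thm:quasi}, valid for all of the finitely many $P$. Put $\delta_0=\min\{2\sigma_0,\frac12\}$. The function $\Psi$ of Equation \eqref{eq:Psi} satisfies
\[ \tfrac12\delta_0\le\Psi'(t)\le\delta_0\quad\text{and}\quad\Psi''(t)=\tfrac14\delta_0t^{-3/2}\qquad\forall t\ge1. \]

\begin{proof}[Proof of Theorem \ref{thm:key}]
Write $\mathsf m(t)=\mu_\phi(\{h\ge t\})$. Since $\phi$ is bounded, Proposition \ref{prop:height}(1) shows that $\cN(\phi)<\infty$. We will find $t_*$, independent of $\phi$, such that
\[ e^{\Psi(t_0)}\mathsf m(t_0)\le\tfrac12\cN(\phi)\qquad\forall t_0\ge t_*. \]
The theorem then holds with $b=e^{\Psi(t_*)}$.

Suppose that this inequality fails at some large $t_0$. Then $\mathsf m(t_0)>0$ and
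\begin{equation}\label{eq:peak}
\mathsf m(t)\le2\,\mathsf m(t_0)e^{\Psi(t_0)-\Psi(t)}\qquad\forall t\ge1.
\end{equation}
In particular there is a constant $C_2\ge1$ such that $\{t_0\le h<t_0+C_2\}$ has mass at least $\frac12\mathsf m(t_0)$. For a given $P$ and $\ell>0$ consider the slab
\[ \Omega_\ell=\{g\in P(F)\backslash G(\Ade) : t_P(g)\ge t_0-\ell,\ h(g)\le t_0+\ell\}. \]
As $t_P\le h$, we have $|t_P-t_0|\le\ell$ on $\Omega_\ell$. The images of the sets $\Omega_{C_2}$ for the various $P$ cover $\{t_0\le h<t_0+C_2\}$. So we may fix $P$ with $\int_{\Omega_{C_2}}|\phi|^2\ge c\,\mathsf m(t_0)$.

Let $\varepsilon$ be as in Proposition \ref{prop:height}(2) and set
\[ \ell=\tfrac12\varepsilon t_0,\qquad\sigma=\tfrac12\Psi'(t_0),\qquad Q=\exp(t_0^{1/3}). \]
Let $\varphi=\phi\cdot1_{\Omega_\ell}$ and $f=e^{\sigma(t-t_0)}\tilde\varphi\in\cH$. The vector $f$ has width at most $t_0$ and is fixed by $P(\cO_v)$ at all split places. Moreover
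\begin{equation}\label{eq:lower}
\|f\|^2\ge c\,\mathsf m(t_0).
\end{equation}

Let $v$ be a split place with $Q\le q_v\le2Q$, let $\chi_v$ be the Satake parameter of $\phi$ and let $s\in\cF$. The operator $T_v(s)$ is supported on the double cosets of a fixed finite set of cocharacters. It is therefore a combination of at most $Q^C$ right translations $g'$, with coefficients at most $Q^C$. Each of these translations changes every $t_{P'}$, and hence $h$, by at most $w=C\log Q$.

Since $T_v(s)\phi=s(\chi_v)\phi$, the value of $T_v(s)\varphi-s(\chi_v)\varphi$ at $g$ is the corresponding combination of the numbers
\[ \phi(gg')\big(1_{\Omega_\ell}(gg')-1_{\Omega_\ell}(g)\big). \]
Such a number vanishes unless $gg'$ lies in $\partial=\Omega_{\ell+w}\setminus\Omega_{\ell-w}$. Right translations preserve the measure, so that
\begin{equation}\label{eq:boundary}
\|T_v(s)^\sigma f-s(\chi_v)f\|^2\le Q^C\int_\partial e^{2\sigma(t_P-t_0)}|\phi|^2.
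\end{equation}

For large $t_0$ we have $w\le\ell/2$. Then $\partial$ injects into $G(F)\backslash G(\Ade)$ by Proposition \ref{prop:height}(2). Every point of $\partial$ satisfies $h>t_0+\ell-w$ or $t_P<t_0-\ell+w$. The integral in Equation \eqref{eq:boundary} is thus at most
\[ e^{2\sigma(\ell+w)}\,\mathsf m(t_0+\ell-w)+e^{2\sigma(w-\ell)}\,\mathsf m(t_0-\ell-w). \]
The strict convexity of $\Psi$ gives
\[ \Psi(t)-\Psi(t_0)\ge2\sigma(t-t_0)+c\sqrt{t_0}\qquad\text{whenever}\quad\ell/2\le|t-t_0|\le2\ell. \]
By Equation \eqref{eq:peak} the integral is at most $4\,\mathsf m(t_0)e^{4\sigma w-c\sqrt{t_0}}$. Taking Equation \eqref{eq:lower} into account we obtain
\[ \|T_v(s)^\sigma f-s(\chi_v)f\|\le\exp\big(Ct_0^{1/3}-ct_0^{1/2}\big)\|f\|\le Q^{-1}\|f\| \]
provided that $t_0$ is large.

For large $t_0$ we also have $Q\ge(2t_0)^{C_0}$. A set $S$ as required in Theorem \ref{thm:quasi} exists as well. This follows from the Chebotarev density theorem in the case of Theorem \ref{thm:main}, and it is the hypothesis in the case of Theorem \ref{thm:general}. The vector $f/\|f\|$ now contradicts Theorem \ref{thm:quasi} with $D=t_0$. None of the lower bounds imposed on $t_0$ depends on $\phi$.
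\end{proof}

\subsection*{Effective non-escape of mass}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general} and of Corollary \ref{cor:tight}]
The key inequality gives $\cN(\phi)\le2b$. Hence
\[ \mu_\phi(\{h\ge t\})\le2b\,e^{-\delta_0t/2}\qquad\forall t\ge4. \]
By Proposition \ref{prop:height}(3) this implies Equation \eqref{eq:main} for small $r$, and then for all $r<1$ after increasing $\beta$. By Proposition \ref{prop:height}(1) it also shows that the measures $\mu_\phi$ form a tight family, which is the corollary.
\end{proof}

\end{document}
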